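\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\theoremstyle{definition}
\newtheorem{emptythm}{}[section]

\newcommand{\too}{\longrightarrow}
\newcommand{\h}{\mathrm{h}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fields}{\mathfrak{Fields}}
\newcommand{\Clim}{C_{\lim}}
\newcommand{\rlim}{\rho_{\lim}}
\newcommand{\van}{\Lambda_{\mathrm{van}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\MGL}{MGL}
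\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Rost nilpotence and rational coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\h$ be a coherent cohomology theory. We show that the Rost nilpotence principle holds for the $\h$-motives of projective homogeneous varieties as soon as it holds for the point. It holds for all smooth projective varieties, or merely for all twisted forms of cellular varieties, if and only if the coefficient ring of $\h$ is a $\Q$-algebra. In particular it fails for $K_0$ and for every Morava $K$-theory.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $X$ be a smooth projective variety over a field of characteristic zero and $\h$ an oriented cohomology theory. The Rost nilpotence principle asserts that an endomorphism of the $\h$-motive of $X$ is nilpotent if it vanishes over some field extension. It allows one to descend motivic decompositions from a splitting field. Rost~\cite{Ro98} discovered it for Chow motives of quadrics. Gille and Vishik~\cite{GV18} introduced coherent theories as its natural setting, and proved it under two hypotheses: $\h$ is generically constant, and $X$ is projective homogeneous.

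\smallbreak

In this article we decide when each hypothesis can be removed. For an arbitrary coherent theory $\h$ over $k$, and varieties over finitely generated extensions of $k$, we prove:
\begin{itemize}
\item[(A)] {\it The principle holds for all projective homogeneous varieties if and only if it holds for the point} (Theorem~\ref{PHV}).
\item[(B)] {\it It holds for all smooth projective varieties if and only if it holds for all geometrically cellular ones, if and only if $\h(k)$ is a $\Q$-algebra} (Corollary~\ref{MainCor}).
\end{itemize}
Statement (A) contains the theorem of Gille and Vishik, and comes from a refinement of their argument. Our main result is (B). For every prime $p$ we construct a cobordism motive which is a summand of a geometrically cellular variety, vanishes over an extension of degree $p$, and yet is non-zero in {\it every} coherent theory in which $p$ is not invertible. The conjecture for Chow groups is thus false, and no change of coherent theory short of rational coefficients repairs it. This is not a formal consequence of the Chow case: a non-zero Chow motive lifts to cobordism, but the lift could a priori vanish in $K_0$, in a given Morava $K$-theory, or in a quotient of a free theory.

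\smallbreak

The proof compares two super vector spaces attached to a variety $X$ over $k(s)$ which is split by a cyclic extension of $k$ of degree $p$. One is the Tate cohomology of the geometric Chow group. The other is obtained by letting $s$ tend to $0$ and applying Tate cohomology to each term of the weight complex of the limit motive. We find an $X$ for which the second space is larger, whatever the formal group law. An idempotent of a symmetric group then separates their tensor powers, and this produces the required summand of a power of $X$.

\smallbreak

The use of such idempotents is due to J.~Smith, see \cite[App.~C]{Ra92}. Kuhn and Lloyd~\cite{KL24} used them to pass between vanishing theorems and dimension inequalities in fixed point theory. Tensor functors obtained by killing anisotropic varieties and taking weight complexes come from the work of Bachmann~\cite{Ba17} and Vishik~\cite{Vi22}. Our twisted products were suggested by the examples of jumping cohomology in \cite[Sect.~2]{BMS18}.

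\section{Coherent theories and their motives}

\begin{emptythm}
{\bf Notations and conventions.}
All base fields have characteristic zero, and $\Fields_k$ is the category of finitely generated extensions of $k$. We write $\Omega$ for algebraic cobordism~\cite{LM07} and $\Laz$ for the Lazard ring. Tate twists are denoted by $\{i\}$. A variety is {\it cellular} if it has a filtration by closed subsets whose successive differences are affine spaces.
\end{emptythm}

\begin{emptythm}\label{Coh}
{\bf Coherent theories.}
A {\it coherent theory} over $k$ \cite[2.4, 2.6]{GV18} consists of oriented cohomology theories $\h=\h_F$ on smooth quasi-projective $F$-schemes, for $F\in\Fields_k$, with exact localization sequences
\[
\h(Z)\too\h(V)\too\h(V\setminus Z)\too 0. \tag{LOC}
\]
Here $\h(Z)$ is generated by projective push-forwards from smooth varieties. Moreover, for a smooth morphism $V\to U$ of smooth $F$-schemes with $U$ integral, one is given ring isomorphisms
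\[
\colim_{\emptyset\neq U'\subseteq U}\h_F(V\times_UU')\;\simeq\;\h_{F(U)}(V\times_U\Spec F(U)), \tag{COH}
\]
which are transitive and commute with pull-backs and push-forwards. We put $\h(F)=\h_F(\Spec F)$. The theory is {\it generically constant} if $\h(k)=\h(F)$ for all $F$. The free theories $R\otimes_\Laz\Omega$, among them $\CH$, $K_0$ and the Morava $K$-theories, are coherent and generically constant \cite[2.12, 4.5]{GV18}.

Every theory receives a canonical morphism from $\Omega$. Hence, for an extension of finite degree $m$, base change followed by the push-forward $\cores$ is multiplication by $m$. Note also that $\h(F)=\h(F(t))$. Indeed, for $U\subseteq\A^1$ open and non-empty, $\h(F)=\h(\A^1)\to\h(U)$ is onto by (LOC), and is split by a rational point.
\end{emptythm}

\begin{emptythm}
{\bf The Rost nilpotence principle.}
For $X$ smooth and projective over $F\in\Fields_k$, let $\End_F(X)_\h$ be the ring of $\h$-correspondences of degree $0$. The {\it Rost nilpotence principle} holds for $X$ if the kernel of $\End_F(X)_\h\to\End_E(X_E)_\h$ consists of nilpotent elements for all $E\in\Fields_F$.

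For Chow groups it has been conjectured for all $X$, see \cite[3.3]{GV18}. It is known for projective homogeneous varieties \cite{CGM05,Br05}, for surfaces \cite{Gi10,Gi14}, and for some threefolds \cite{Gi18,Di19}. Kumallagov~\cite{Ku26} gives further cases and bounds for the exponents. Rosenschon and Sawant~\cite{RS18} proved an \'etale analogue for all $X$. Ottem~\cite{Ot26} found a non-zero homologically trivial projector on a complex threefold; being defined over $\C$, it survives all field extensions. For general theories the closest earlier result is \cite[Cor.~4.4]{GV18}, recalled in the introduction.
\end{emptythm}

\begin{emptythm}\label{Rational}
{\bf Lemma.}
{\it If $\h$ is coherent and $\h(k)$ is a $\Q$-algebra, then all base change maps $\h_F(V)\to\h_E(V_E)$ are injective.}

\begin{proof}
By (COH) a class in the kernel vanishes on $U\times_FV$ for some smooth model $U$ of $E$. Restricting to a closed point of $U$ and pushing forward, we see that it is torsion.
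\end{proof}
\end{emptythm}

\begin{emptythm}\label{PHV}
{\bf Theorem.}
{\it Let $\h$ be a coherent theory over $k$. The Rost nilpotence principle holds for all projective homogeneous varieties over all $F\in\Fields_k$ if and only if the kernel of $\h^0(F)\to\h^0(E)$ consists of nilpotent elements for all $F\subseteq E$ in $\Fields_k$.}

\begin{proof}
The condition is the principle for the point, so it is necessary. Assume that it holds. We begin with two observations.

First, let $\alpha$ be an endomorphism of a sum of Tate motives with $\alpha_E=0$. It is a matrix over $\h(F)$, and the non-leading coefficients of its characteristic polynomial have degree $0$ and vanish over $E$. They are therefore nilpotent, and so is $\alpha$ by Cayley--Hamilton.

Second, let $\alpha\in\End_F(X)_\h$, let $Y$ be smooth and projective, and suppose that $\alpha_{F(y)}$ is nilpotent for all $y\in Y$. Then every element of $\h(Y\times X)$ is killed by a power of $\alpha$. Indeed, by resolution of singularities and \cite[Lem.~2.3]{GV18}, a class supported over a closed subset of $Y$ of dimension $\le d$ is a finite sum of push-forwards from varieties $Y'\times X$, where $Y'$ resolves a subvariety of $Y$ of dimension $\le d$. These push-forwards commute with $\alpha$. By \cite[4.1]{GV18}, a power of $\alpha$ which vanishes over $F(Y')$ sends $\h(Y'\times X)$ to classes supported over proper closed subsets of $Y'$. Induction on $d$ gives the claim.

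Now let $X$ be projective homogeneous and $\alpha_E=0$. Consider decompositions $X\simeq\bigoplus_{i=1}^lY_i\{n_i\}$, with each $Y_i$ projective homogeneous over a finite extension of $F$, which are induced by decompositions of cobordism motives. The number $l$ is bounded by the geometric rank of $X$. We use descending induction on $l$, for all $F$ simultaneously. If $Y_i\ne\Spec F$ and $y\in Y_i$, then $(Y_i)_{F(y)}$ is disconnected, or isotropic of positive dimension. It thus decomposes into at least two such summands, by \cite{CGM05,Br05} and \cite[Sect.~2]{VY07}. So $\alpha_{F(y)}$ is nilpotent by induction. By the second observation, some power $\beta$ of $\alpha$ vanishes on all summands with $Y_i\ne\Spec F$. Then $\beta=\beta\varepsilon$, where $\varepsilon$ is the projector onto the remaining Tate summands. Finally $\beta^{m+1}=\beta(\varepsilon\beta\varepsilon)^m$ vanishes for large $m$ by the first observation.
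\end{proof}
\end{emptythm}

\section{Tate cohomology of motives}\label{TateSect}

\noindent
From now on $p$ is a prime and $L/k$ is a cyclic extension of degree $p$ with group $G=\langle\sigma\rangle$. We put $\Tr=\sum_{i=0}^{p-1}\sigma^i$, and call the elements in its image {\it traces}.

\begin{emptythm}\label{Lattices}
{\bf Lattices.}
Let $\kappa$ be a perfect field of characteristic $p$ and $W$ its ring of Witt vectors. A {\it lattice} is a $W[G]$-module $\Lambda$ which is free of finite rank over $W$. We regard its $2$-periodic Tate cohomology
\[
\hH(\Lambda)=\hH^0(G,\Lambda)\oplus\hH^1(G,\Lambda)
\]
as a super vector space over $\kappa$. A super vector space has {\it dimension} $(a|b)$ if its even and odd parts have dimensions $a$ and $b$, and we put $\sdim=a-b$.

\medbreak\noindent
{\bf Lemma.}
{\it The functor $\hH$ is symmetric monoidal, and $\sdim\hH(\Lambda)$ is the value of the character of $\Lambda$ at $\sigma$. It induces an equivalence from lattices, with morphisms taken modulo traces, to finite dimensional super vector spaces.}

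\begin{proof}
The cup product $\hH(\Lambda)\otimes\hH(\Lambda')\to\hH(\Lambda\otimes\Lambda')$ is graded commutative and compatible with the exact hexagons attached to short exact sequences in $\Lambda$. For $\Lambda=W$ and $\Lambda=W[G]$ it is bijective and the formula for $\sdim$ holds. Both assertions follow for $W[G]/W=W[\zeta_p]$. They then follow for all $\Lambda$, since $\Lambda/\Lambda^G$ is free over the discrete valuation ring $W[\zeta_p]$. Morphisms modulo traces form the group $\hH^0(G,\Lambda^\vee\otimes\Lambda')$, so monoidality gives full faithfulness. The even and the odd line are the images of $W$ and $W[\zeta_p]$.
\end{proof}
\end{emptythm}

\begin{emptythm}\label{Smith}
{\bf Lemma.}
{\it Given $a,b\ge0$ there are $n\geq1$ and a central idempotent $e\in\Z_{(p)}[\mathfrak S_n]$ with the following property. For a super vector space $U$ in characteristic $p$, one has $eU^{\otimes n}=0$ if $U$ has dimension $(a|b)$, and $eU^{\otimes n}\ne0$ if $U$ has dimension $(a'|b')$ with $a'>a$ and $b'\ge b$.}

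\begin{proof}
Let $d=a+\lfloor b/(p-1)\rfloor+1$, and let $\mu=((p-1)d,\dots,2(p-1),p-1)$, a partition of some $n$. Its hook lengths have the form $pt+j$ with $1\le j\le p-1$. By the hook formula, the central idempotent $e\in\Q[\mathfrak S_n]$ of $\mu$ has coefficients in $\Z_{(p)}$. As $U$ is obtained from a free super module over $\Z_{(p)}$, the rank of $e$ on $U^{\otimes n}$ can be computed in characteristic zero. By the hook theorem of Berele and Regev~\cite{BR87}, it is non-zero in dimension $(x|y)$ precisely when $\mu_{x+1}\le y$. By the choice of $d$ we have $\mu_{a+1}>b\ge\mu_{a+2}$.
\end{proof}
\end{emptythm}

\begin{emptythm}\label{ModL}
{\bf Motives modulo $L$.}
We use the six operations on the motivic stable categories $\SH$ and on modules over the cobordism spectrum $\MGL$ \cite{Ay07,CD19}, with $\{i\}=(i)[2i]$. For smooth $V$ the group $\MGL^{2j+i,j}(V)$ is zero if $i>0$ and is $\Omega^j(V)$ if $i=0$, see \cite{Le09} and \cite[Sect.~8]{Ho15}. By duality \cite{De08}, cobordism motives therefore form a full tensor subcategory of the homotopy category of $\MGL$-modules.

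Let $\check C$ be the \v{C}ech nerve of $\Spec L$. The cone $\widetilde C$ of $\Sigma^\infty\check C_+\to\one$ is an idempotent algebra in $\SH(k)$ which vanishes over $L$. Let $\mathcal D$ be the symmetric monoidal stable $\infty$-category of modules over $\bE=\MGL\wedge\widetilde C$. For $f:V\to\Spec k$ put $C(V)=\bE\wedge f_*\one$. If $V$ is smooth, this is dual to $M(V)=\bE\wedge\Sigma^\infty V_+$.

Call a $k$-scheme of finite type {\it induced} if it has a finite stratification by $L$-schemes. By localization and the projection formula for $\Spec L\to\Spec k$,
\begin{equation}\label{Kill}
\widetilde C\wedge f_!\mathcal F=0=\widetilde C\wedge f_*\mathcal F\qquad\text{for $V$ induced and all }\mathcal F\in\SH(V).
\end{equation}

The spectrum $\widetilde C$ is obtained from $\one$ by attaching the cells $\Sigma^m(\Spec L^{\otimes m})_+$ for $m\ge1$. So, for smooth projective $V$ and $V'$, the group $\Hom(M(V),M(V')\{j\}[i])$ vanishes for $i>0$. For $i=0$ it is the group of $\Omega$-correspondences of the appropriate degree modulo corestrictions from $L$. By \cite[Thm.~4.3.2, Prop.~5.2.2]{Bo10} the thick subcategory $\mathcal T\subset\mathcal D$ generated by these $M(V)\{j\}$ has a bounded weight structure. Its heart $\mathcal H$ consists of the summands of their finite sums. The weight complex functor
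\[
t:\mathcal T\too K^b(\mathcal H)
\]
is exact and is the identity on $\mathcal H$. Since $\mathcal H$ is closed under tensor products, $t$ is symmetric monoidal by Aoki's theorem \cite[Sect.~4]{Ao20}.
\end{emptythm}

\begin{emptythm}\label{Rho}
{\bf The functor $\rho$.}
Call a smooth projective $V$ {\it $L$-split} if $V_L$ is stratified by open subsets of affine spaces. By localization the diagonal of $V_L$ is then a sum of external products. So the Chow motive of $V_L$ is a sum of Tate motives, and by \cite[Sect.~2]{VY07} so is its cobordism motive.

Fix a ring homomorphism $\Laz\to\kappa$, ignoring gradings. Lift it to $\Laz\to W$, which is possible as $\Laz$ is a polynomial ring. For $L$-split $V$ we obtain a lattice
\[
\Lambda(V)=\Omega(V_L)\otimes_\Laz W .
\]
This is a tensor functor with respect to $\Omega$-correspondences, and corestrictions from $L$ act as traces. So $\hH\Lambda$ is a tensor functor on the part of $\mathcal H$ generated by $L$-split varieties. It does not see Tate twists.

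Let $\mathcal S\subset\mathcal T$ be the thick subcategory generated by the twists of motives of $L$-split varieties. For $M\in\mathcal S$ we put
\[
\rho^i(M)=H^i\big(\hH\Lambda(t(M))\big),\qquad\rho(M)=\bigoplus_i\rho^i(M).
\]
A class in $\rho^i$ of Tate degree $\epsilon$ is given the parity $i+\epsilon$. Then $\rho$ is a cohomological and symmetric monoidal functor from $\mathcal S$ to super vector spaces over $\kappa$.
\end{emptythm}

\begin{emptythm}\label{Curves}
{\bf Good varieties and curves on them.}
A variety $V$ is {\it good} if it is open, with induced complement, in a geometrically connected $L$-split variety $\bar V$. By \eqref{Kill} we have $M(V)=M(\bar V)$. Hence
\[
H(V):=\rho(M(V))=\hH\Lambda(\bar V)
\]
does not depend on $\bar V$, is covariant for all morphisms of good varieties, and satisfies the K\"unneth formula. Its dual is $H^*(V):=\rho(C(V))$. All rational points of $V$ have the same class $\mathrm{pt}\in H(V)$.

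Let $\ell$ be the complement in $\PP^1$ of a closed point with residue field $L$. It is good, and the degree identifies $\Pic\ell$ with $\Z/p$. For $\bar V$ as above, the kernel $\widetilde\Omega_1(\bar V_L)$ of the push-forward $\Omega_1(\bar V_L)\to\Laz_1$ maps isomorphically to $\CH_1(\bar V_L)$. For a morphism $c:\ell\to V$, let $[c]\in H(V)$ be the image of the generator of $\widetilde\Omega_1(\PP^1_L)=\Z$. It is an even class.

\medbreak\noindent
{\bf Lemma.}
{\it An integral combination $\sum n_i[c_i]$ vanishes in $H(V)$ if and only if $\sum n_i\deg c_i^*\mathcal L=0$ in $\Z/p$ for all line bundles $\mathcal L$ on $V$.}

\begin{proof}
Extend the $c_i$ to maps $\PP^1\to\bar V$, and $\mathcal L$ to $\bar V$. Multiplication by the first Chern class of $\mathcal L$, followed by the push-forward to the point, gives a linear form on $H(V)$ with value $\deg c_i^*\mathcal L$ on $[c_i]$. This proves necessity. Conversely, $\bar V$ has a rational point, so $\Pic\bar V=(\Pic\bar V_L)^G$. The $G$-modules $\CH_1(\bar V_L)$ and $\Pic\bar V_L$ are free over $\Z$ and dual to each other, so their groups $\hH^0$ are dual. The condition thus says that our combination is a trace in $\widetilde\Omega_1(\bar V_L)$.
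\end{proof}
\end{emptythm}

\section{Nearby cycles and coherent theories}

\begin{emptythm}\label{Nearby}
{\bf The limit of a motive.}
Let $\cO=k[s]_{(s)}$ and $F=k(s)$. For a quasi-projective $\cO$-scheme $\mathcal V$, let $i$ and $j$ be the inclusions of the special fiber $\mathcal V_0$ and of the generic fiber. Ayoub \cite[Chap.~3]{Ay07} constructs exact functors $\Psi:\SH(\mathcal V_F)\to\SH(\mathcal V_0)$ and natural transformations $i^*\to\Psi j^*$. We use the following of his results.
\begin{itemize}
\item[(N1)] $\Psi$ commutes with smooth pull-backs and projective push-forwards.
\item[(N2)] As $k$ has characteristic zero, $\Psi:\SH(F)\to\SH(k)$ is symmetric monoidal. The transformation $i^*\to\Psi j^*$ is monoidal, and is invertible on spectra pulled back from $k$. See \cite[Sect.~3.5]{Ay07}, in particular 3.5.10 and 3.5.17.
\item[(N3)] Suppose that $\mathcal V$ is regular and $\mathcal V_0$ is a reduced divisor with strict normal crossings. Let $Z$ be a component of $\mathcal V_0$ and $\nu:Z^\circ\to Z$ the complement of the other components. Then $\Psi(\one)|_Z=\nu_*\one$ \cite[Thm.~3.3.44]{Ay07}.
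\end{itemize}
For $f:V\to\Spec F$ smooth and projective put
\[
\Clim(V)=\bE\wedge\Psi(f_*\one)\in\mathcal D .
\]
An $\Omega$-correspondence is a map $f_*\one\to\MGL\wedge f'_*\one\{d\}$, and such maps are composed using the product of $\MGL$. By (N2), $\Psi$ preserves this ring spectrum. So $\Clim$ is a contravariant tensor functor on $\Omega$-correspondences over $F$. It kills $\Spec L(s)$, and with it all corestrictions from $L(s)$. When $\Clim(V)$ lies in $\mathcal S$ we put
\[
\rlim(V)=\rho(\Clim(V)).
\]
A class $\beta\in\Omega^d(V)$ then gives a map $\bE\{-d\}\to\Clim(V)$, and so an element $\rlim(\beta)\in\rlim(V)$.
\end{emptythm}

\begin{emptythm}\label{Adapted}
{\bf Coefficients adapted to a theory.}
Let $\h$ be a coherent theory over $k$ such that
\[
1\notin\Tr(\h(L)). \tag{$*$}
\]
Choose a maximal ideal of $\h(L)^G$ containing the ideal of traces, and a maximal ideal $\mathfrak m$ of $\h(L)$ above it. Then $G$ fixes $\mathfrak m$, for otherwise the Chinese remainder theorem would give a trace outside $\mathfrak m$. It acts trivially on $\h(L)/\mathfrak m$, because the trace of a Galois extension is onto. Moreover $p=\Tr(1)\in\mathfrak m$. We take for $\kappa$ an algebraic closure of $\h(L)/\mathfrak m$, with the homomorphism $\Laz\to\h(L)\to\kappa$.
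\end{emptythm}

\begin{emptythm}\label{Factor}
{\bf Proposition.}
{\it Let $\h$ and $\kappa$ be as in \ref{Adapted}, and let $V$ be smooth and projective over $F$ with $\Clim(V)\in\mathcal S$. If $\beta\in\Omega^d(V)$ vanishes in $\h_F(V)$, then $\rlim(\beta)=0$.}

\begin{proof}
The assignment $Y\mapsto\hH\big(\h(Y_L)\otimes_{\h(L)}\kappa\big)$, for $Y$ smooth and projective over $k$, defines an additive functor on all of $\mathcal H$. Applying it to weight complexes gives a cohomological functor $\rho_\h$ on $\mathcal T$. For $L$-split $Y$ the module in question is $\Lambda(Y)/p$. Since $p$ kills Tate cohomology, $\hH(\Lambda)\to\hH(\Lambda/p)$ is injective for every lattice. By \ref{Lattices}, a complex of lattices modulo traces is the sum of a contractible complex and a complex with zero differential. Therefore $\rho\to\rho_\h$ is injective on $\mathcal S$, and it suffices to show that $\beta$ gives zero in $\rho_\h(\Clim(V))$.

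Choose a smooth $k$-variety $\mathcal V$, projective over a neighborhood of $0\in\A^1$, with generic fiber $V$, whose reduced fiber $Z$ over $0$ has strict normal crossings. Let $\iota_m:Z_m\to\mathcal V$ be the components of $Z$. Extend $\beta$ to $\bar\beta\in\Omega^d(\mathcal V)$. After shrinking the neighborhood, (COH) and (LOC) give classes $\gamma_m\in\h(Z_m)$ with
\begin{equation}\label{Vertical}
\bar\beta=\sum_m\iota_{m*}\gamma_m\quad\text{in }\h(\mathcal V).
\end{equation}
Let $\phi:\mathcal V_\cO\to\Spec\cO$ be the projection. The class $\bar\beta$ and the Gysin maps of the $\iota_m$ give morphisms from $\one\{-d\}$ and from $(\phi\iota_m)_*\one\{-1\}$ to $\MGL\wedge\phi_*\one$ in $\SH(\cO)$. Apply $i^*\to\Psi j^*$ to them. Using (N2) and proper base change we obtain morphisms in $\mathcal T$
\[
\bE\{-d\}\xrightarrow{\ \bar\beta\ }C(Z)\xrightarrow{\ \mathrm{sp}\ }\Clim(V),\qquad g_m:C(Z_m)\{-1\}\too C(Z).
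\]
Here $\mathrm{sp}\circ\bar\beta$ is the map defined by $\beta$. Also $\mathrm{sp}\circ g_m=0$, since $j^*(\phi\iota_m)_*\one=0$.

The fiber of $C(Z)\to\bigoplus_lC(Z_l)$ is an iterated extension of the objects $C(Z_I)[1-|I|]$, where $Z_I$ is an intersection of $|I|\ge2$ components. Hence $\rho^0_\h(C(Z))$ injects into $\bigoplus_l\rho^0_\h(C(Z_l))$. The composite of $g_m$ with the restriction to $Z_l$ is the correspondence obtained by pulling back the graph of $\iota_m$ from $Z_m\times\mathcal V$ to $Z_m\times Z_l$. In any oriented theory it acts as $\iota_l^*\iota_{m*}$. So \eqref{Vertical} implies $\bar\beta(1)=\sum_m g_m(\gamma_m)$ in $\rho_\h^0(C(Z))$, and $\mathrm{sp}$ kills this element.
\end{proof}
\end{emptythm}

\section{A degenerating family of norm fibrations}\label{GeomSect}

\noindent
The varieties of this section are defined for any $L/k$. In Lemmas~\ref{Split}, \ref{Delta}, \ref{Upper} and~\ref{Lower} we assume that $k$ contains the $p$-th roots of unity.

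\begin{emptythm}\label{Tori}
{\bf Tori.}
Let $P=R_{L/k}\Gm$, with norm $N:P\to\Gm$, and put
\[
T=\ker N,\qquad S=P/\Gm\ \subset\ \bar S=\PP(L)\simeq\PP^{p-1}.
\]
The complement $\{N=0\}$ of $S$ is induced, so $S$ is good. The group $\Pic S=\Z/p$ is generated by the $\Gm$-torsor $P\to S$. The map $w\mapsto\sigma(w)/w$ is an isomorphism $S\simeq T$.

Resolve equivariantly the closure of the graph of $N:R_{L/k}\A^1\to\A^1$ in $\PP(L\oplus k)\times\A^1$. This gives a smooth toric $P$-variety $\cR\supset R_{L/k}\A^1$ with a projective morphism $N:\cR\to\A^1$. Its fan has support $\{\sum n_i\ge0\}\subset\mathbb R^p$. A $G$-stable cone has an invariant vector in its relative interior, and so is zero or the positive orthant. Thus $G$ permutes freely the geometric orbits outside $R_{L/k}\A^1$. In particular $\bar T=N^{-1}(1)$ is an $L$-split compactification of $T$ with induced boundary.

All our constructions can first be made for the split algebra $\Q^p$ in place of $L$, equivariantly for the cyclic permutation of the factors, and then twisted by $L/k$. We make all choices in this way. So each variety $V$ below is the twist of a $G$-variety defined over $\Q$ or $\Q(s)$. We denote the complex points of the latter by $V(\C)$, sending $s$ to a transcendental number. If $V$ is $L$-split, then $\CH(V_L)=H_*(V(\C),\Z)$ as a $G$-module. The character of $G$ on the graded free $\Laz$-module $\Omega(V_L)$ takes values in $\Laz_0=\Z$, and so agrees with that on $\CH(V_L)$. By \ref{Lattices} and the Lefschetz formula, the good varieties below satisfy
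\begin{equation}\label{Lefschetz}
\sdim H(V)=\chi\big(V(\C)^G\big)\qquad\text{for every }\Laz\to\kappa .
\end{equation}
\end{emptythm}

\begin{emptythm}
{\bf Norm fibrations.}
The following is a variant of Artin's models for degenerating Severi--Brauer varieties~\cite{Ar82}. Let $V$ be smooth, $\varphi\in k(V)^\times$, and let $E$ be a divisor on $V_L$ such that $\Delta=\dv\varphi+N_{L/k}E$ is a smooth reduced effective divisor. Locally on $V$ write $E=\dv m$ with $m\in L(V)^\times$. Then $N(m)\varphi$ is an equation of $\Delta$. The schemes
\[
\{(x,z)\in V\times\cR\ :\ N(z)=(N(m)\varphi)(x)\}
\]
glue, by $z\mapsto(m'/m)z$, to a projective $V$-scheme $V\langle\varphi,E\rangle$. It is smooth over $k$, because $N$ is smooth over $\Gm$ and $N(m)\varphi$ is smooth along $\Delta$. The torus $T$ acts on it through $z$. It does not change if $(\varphi,E)$ is replaced by $(N(m)\varphi,E-\dv m)$ for some $m\in L(V)^\times$.
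\end{emptythm}

\begin{emptythm}\label{AB}
{\bf The varieties $A$ and $B$.}
Let $Y\to S$ be the $\PP^1$-bundle obtained by adding sections $S_0$ and $S_\infty$ to the torsor $P\to S$. The tautological point $\xi\in L(Y)^\times$ of $P$ has divisor $S_0-S_\infty$, and $u=N(\xi)$ is a morphism $Y\to\PP^1$. Put
\[
A=Y\langle1+u,\,S_\infty\rangle,\qquad B=Y\langle g(u),\,pS_\infty\rangle,\qquad\text{where }g(u)=\prod_{j=1}^p(1+j^pu).
\]
Both are smooth and projective over $S$, with geometrically rational fibers of dimension $p$. We write $q:B\to S$ for the projection and $B_1$ for its fiber over $1$.

Away from $S_\infty$ the equation of $A$ is $N(z)=1+u$. Away from $S_0$ it is $N(z^\sharp)=1+u^{-1}$, where $z^\sharp=\xi^{-1}z$. The coordinates $z$ and $z^\sharp$ identify the parts of $A$ over $S_0$ and over $S_\infty$ with $S\times\bar T$. We get two closed embeddings
\[
i_0,\,i_\infty\ :\ D:=B\times\bar T\too A_B:=A\times_SB .
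\]
The corresponding equations of $B$ are $N(z)=g(u)$ and $N(u^{-1}z)=u^{-p}g(u)$. So $q$ has three disjoint sections: $b_0$, given by $z=1$ over $S_0$; its translate $b$ by a non-trivial element of $T(k)$; and $b_\infty$, given by $u^{-1}z=p!$ over $S_\infty$.

The torus $T$ also acts on $Y$ by multiplying $\xi$, and this preserves $u$. The action lifts to $A$ and to $B$ with $z$ kept fixed. We call it the {\it horizontal} action. For this action $b_0$ and $b_\infty$ are equivariant, while $\tau\in T$ multiplies the coordinate $z^\sharp$ of $A$ by $\tau^{-1}$. It also identifies the fiber $T\times_SB$ of $u:Y\times_SB\to Y\to\PP^1$ over $1$ with $T\times B_1$.
\end{emptythm}

\begin{emptythm}\label{Family}
{\bf The family.}
Let $r$ be a positive multiple of $p$. In the $r$-fold fiber power of $Y_\cO$ over $S_\cO$, let $\mathcal Y$ be the closure of the locus $\xi_m=s\,\xi_{m+1}$, $1\le m<r$. Locally on $S$, it is the product of $S$ with the standard degeneration of $\PP^1$ to a chain of $r$ lines, which has equations $xy=s$ at the nodes. The divisors $u_m=-1$ are disjoint and smooth over $\cO$. Put
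\[
\mathcal A=\mathcal Y\Big\langle\prod_m(1+u_m),\ \sum_m\mathrm{pr}_m^*S_\infty\Big\rangle .
\]
This scheme is regular and projective over $S_\cO$, and its special fiber is reduced with strict normal crossings. Its generic fiber is
\[
Y_F\langle f(u),\,rS_\infty\rangle,\qquad\text{where }f(u)=\prod_{m=0}^{r-1}(1+s^{pm}u).
\]
On the $m$-th component of $\mathcal Y_0$ we have $u_l=0$ for $l<m$ and $u_l=\infty$ for $l>m$. The coordinate $z\prod_{l>m}\xi_l^{-1}$ therefore identifies the component of $\mathcal A_0$ above it with $A$. So $\mathcal A_0$ is a chain of $r$ copies of $A$. The divisor over $S_0$ in each copy is glued to the divisor over $S_\infty$ in the next one by the identity of $S\times\bar T$.

Let $u$ and $v$ be the two functions on $Y\times_SY$ given by $u$. Choose a smooth projective toric compactification $Z$ of $Y\times_SY$, independent of $r$, on which $u$, $v$ and the projection to $\bar S$ are morphisms. Put $Z_g=Z\langle g(v),v^*\infty\rangle$ and
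\[
X=Z_F\big\langle f(u),\tfrac rp\,u^*\infty\big\rangle\times_Z Z_g .
\]
The preimage of $S$ in $X$ is $\mathcal A_F\times_SB$.
\end{emptythm}

\begin{emptythm}\label{Split}
{\bf Lemma.}
{\it The $F$-variety $X$ is smooth, projective, $L(s)$-split and geometrically cellular. The $k$-varieties $A$, $B$, $A_B$ and $D$ are good.}

\begin{proof}
On the open torus $P\times_SP$ of $Z$ we have $v=\omega^pu$, where $\omega\in\Gm$ is the ratio of the two points. Over $L$ the characters $u,\omega$ are part of a basis. On any orbit of $Z_L$, each of $u,v$ is identically $0$, identically $\infty$, or a primitive character. If both are characters, then $u,\omega$ are again part of a basis. Hence the divisors $f(u)=0$ and $g(v)=0$ are smooth and transversal, and $X$ is smooth.

Each of these divisors meets each orbit in a disjoint union of split tori. So does their intersection, because the quotient of a root of $g$ by a root of $f$ is a $p$-th power. Thus $Z_{L(s)}$ has a stratification by open subsets of split tori which is compatible with both divisors. Line bundles on a stratum are trivial, so over it each of the two norm fibrations is a product with fiber $\bar T_L$ or $N^{-1}(0)_L$. These fibers are unions of split tori. So $X$ is $L(s)$-split.

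The components of $Z_L$ over $\bar S\setminus S$ are permuted freely by $G$. Hence $S_\infty\times_SY$ extends to a toric divisor $E$ on $Z_L$ with $N_{L/k}E=u^*\infty$. By the argument just given, $Z\langle1+u,E\rangle\times_ZZ_g$ is an $L$-split compactification of $A_B$. Its boundary lies over $\bar S\setminus S$ and so is induced. The varieties $A$ and $B$ are treated in the same way, starting from a toric compactification of $Y$. It follows that $D$ is good.

Finally we work over an algebraic closure of $F$. The diagonal action of $T$ on $Z$ and its actions on the two norm fibrations give an action of $T^3$ on $X$, whose generic orbits have codimension $2$. Let $\Phi$ be a component of the fixed locus, and $U$ an invariant affine open subset meeting it. Then $\Phi\cap U$ is closed in the quotient $U/\!\!/T^3$, which is unirational of dimension $\le2$. So $\dim\Phi\le2$, and if $\Phi$ is a surface it is rational by Castelnuovo's theorem. By \cite{BB73}, $X$ is filtered by affine space bundles over the components $\Phi$. As $X$ has no odd cohomology, the fixed curves are rational as well. Smooth projective rational curves and surfaces are cellular. Over their cells the bundles of \cite{BB73} are vector bundles, hence trivial. So $X$ is cellular.
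\end{proof}

The next lemma is the source of the excess in the limit.
\end{emptythm}

\begin{emptythm}\label{Delta}
{\bf Lemma.}
{\it Let $\lambda:\ell\to S$ be the intersection of $S$ with a rational line in $\bar S$, and let $\theta\in H(T)=H(\bar T)$ be the image of $[\lambda]$ under $S\simeq T$. Put
\[
\gamma=[b_0\lambda]-[b_\infty\lambda]\in H(B),\qquad\delta=\gamma\otimes\theta\in H(D).
\]
Then $\delta\ne0$, and $i_{0*}\delta=i_{\infty*}\delta=0$ in $H(A_B)$.}

\begin{proof}
We use the lemma in \ref{Curves} repeatedly. It gives $\theta\ne0$. It also gives $\gamma\neq0$, since the pull-back of $\mathcal O_Y(S_0)$ has degree $\pm1$ on $b_0\lambda$ and degree $0$ on $b_\infty\lambda$. So $\delta\ne0$.

The fibers of $A$ and $B$ over $S$ are smooth, projective and geometrically rational, and both fibrations have sections. By the seesaw principle, every line bundle on $A_B$ is a tensor product of pull-backs from $A$ and from $B$. Now $i_{0*}(\gamma\otimes\mathrm{pt})-i_{\infty*}(\gamma\otimes\mathrm{pt})$ is the alternating sum of the four lifts of $\lambda$ given by two sections of $A$ and two sections of $B$. On this sum every such pull-back has degree zero. Therefore
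\begin{equation}\label{Square}
i_{0*}(\gamma\otimes\mathrm{pt})=i_{\infty*}(\gamma\otimes\mathrm{pt}).
\end{equation}
Similarly, the diagonal of $T$ sends $\theta$ to $\theta\otimes\mathrm{pt}+\mathrm{pt}\otimes\theta$, and the inversion sends $\theta$ to $-\theta$. The homomorphism $T\to P\to S$ induces zero on Picard groups, and so sends $\theta$ to $0$.

Write $*$ for the action of $H(T)$ induced by the horizontal action. By the last remark $\theta*[\lambda]=0$. Since $b_0$ and $b_\infty$ are equivariant, $\theta*\gamma=0$. The horizontal action is trivial on the factor $\bar T$ of $i_0(D)$, and is by inverse translation on the factor $\bar T$ of $i_\infty(D)$. Hence
\begin{align*}
\theta*i_{0*}(\gamma\otimes\mathrm{pt})&=i_{0*}\big((\theta*\gamma)\otimes\mathrm{pt}\big)=0,\\
\theta*i_{\infty*}(\gamma\otimes\mathrm{pt})&=i_{\infty*}\big((\theta*\gamma)\otimes\mathrm{pt}-\gamma\otimes\theta\big)=-i_{\infty*}\delta .
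\end{align*}
By \eqref{Square} we get $i_{\infty*}\delta=0$. Now let $\theta$ act on \eqref{Square} through the action of $T$ on the coordinate $z$ of $A$ instead. This gives $i_{0*}\delta=i_{\infty*}\delta$.
\end{proof}
\end{emptythm}

\section{Proof that Rost nilpotence for all varieties forces rational coefficients}

\noindent
Below $O(1)$ denotes a quantity bounded independently of $r$ and of $\Laz\to\kappa$. We put $\chi_1=\chi(B_1(\C)^G)$.

\begin{emptythm}\label{Upper}
{\bf Lemma.}
{\it Let $(a|b)$ be the dimension of $\hH\big(\CH(X_{L(s)})\otimes\Z_p\big)$. Then
\[
a-b=-rp(p-1)\chi_1+O(1)\qquad\text{and}\qquad b\le2rp(p-1)+O(1).
\]}

\begin{proof}
In this proof all varieties are replaced by the complex $G$-varieties of \ref{Tori}, and $H_*$, $H^*$ denote singular homology and cohomology with coefficients in $\Z_p$. The independence of the compactification in \ref{Curves} applies to them, by taking $k=\C(t)$.

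\smallbreak
{\it The local model.} Comparing $\bar T$ with $\PP^{p-1}$ shows that $\hH(H_*\bar T)$ has dimension $(p|0)$. The scalars contract $\cR$ to the proper fiber $N^{-1}(0)$. So $\cR$ has a Bia{\l}ynicki-Birula decomposition, and $H^*\cR$ is free and even. The $P$-equivariant cohomology of $\cR$, which is the Stanley--Reisner ring of the fan, is therefore free over the symmetric algebra of the character lattice $\Xi$.

Let $J$ be the kernel of the restriction of equivariant cohomology to $\A^p$. It is also free over the symmetric algebra. By \ref{Tori}, $G$ permutes its monomial basis freely. The Koszul complex $J\otimes\bigwedge^*\Xi$ is thus a finite resolution of the reduced cohomology of $\cR$ by free $\Z_p[G]$-modules. Hence $\hH(H^*\cR)$ and $\hH(H_*\cR)$ have dimension $(1|0)$ and come from degree $0$.

The map $H^*\cR\to H^*\bar T$ is onto, as the target is generated by toric divisors. So we have an exact sequence of lattices concentrated in even degrees
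\[
0\too H_*\bar T\too H_*\cR\too\van:=H_*(\cR,\bar T)\too0 .
\]
It shows that $\hH(\van)$ has dimension $(0|p-1)$.

\smallbreak
{\it The variety $B_1$.} It is fibered over $\PP^1$ with $p^2$ singular fibers, and near each of them it is isomorphic to $\cR$ over a disc. Filter $\PP^1$ by a small disc around the first critical value and by the complement of a small disc around the last one. By excision and Lefschetz duality the three relative homology groups are $H_*\cR$, $\van^{\oplus(p^2-2)}$ and $H^*\cR$. They all lie in even degrees, so they are the quotients of a filtration of $H_*B_1$. The dimension $(a_1|b_1)$ of $\hH(H_*B_1)$ therefore satisfies $a_1\le2$. Also $a_1-b_1=\chi_1$.

\smallbreak
{\it The variety $X$.} We have $X=Z_g\times_{\PP^1}\PP^1\langle f,\frac rp\infty\rangle$, where $Z_g$ maps to $\PP^1$ by $u$. Over $\C^\times$ the variety $Z_g$ is a $G$-equivariant fiber bundle. Its fiber $\Phi$ compactifies $T\times B_1$, and is stratified as in \ref{Split}. So $\hH(H_*\Phi)$ has dimension $(pa_1|pb_1)$.

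Choose a closed topological disc $\Gamma\subset\C^\times$ with the $r$ roots of $f$ in its interior, and a point $x$ on its boundary. Excision gives an isomorphism of $G$-modules
\[
H_*(X_\Gamma,X_x)\simeq(H_*\Phi\otimes\van)^{\oplus r}.
\]
Over the complementary disc $\PP^1\langle f,\frac rp\infty\rangle$ is a product. So $H_*(X,X_\Gamma)\simeq H_*(Z_g,\Phi)\otimes H_*\bar T$ does not depend on $r$, and neither does $H_*X_x=H_*(\Phi\times\bar T)$. The kernels and cokernels of
\[
H_*X\longleftarrow H_*X_\Gamma\too H_*(X_\Gamma,X_x)
\]
are thus generated by $O(1)$ elements, and their Tate cohomology has dimension $O(1)$. We conclude that $a=rp(p-1)b_1+O(1)$ and $b=rp(p-1)a_1+O(1)$.
\end{proof}
\end{emptythm}

\begin{emptythm}\label{Lower}
{\bf Lemma.}
{\it The object $\Clim(X)$ lies in $\mathcal S$. For every $\Laz\to\kappa$ the dimension $(a'|b')$ of $\rlim(X)$ satisfies
\[
a'-b'=-rp(p-1)\chi_1+O(1)\qquad\text{and}\qquad b'\ge2rp(p-1)+r+O(1).
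\]}

\begin{proof}
Let $\mathcal N\in\SH(S)$ be the push-forward of $\Psi(\one)$ along $\mathcal A_0\to S$, and let $c:S\to\Spec k$ be the structure map. For an $\MGL$-module $\cE$ over $S$ put
\[
\Theta(\cE)=\widetilde C\wedge c_!(\mathcal N\wedge\cE)\in\mathcal D .
\]
By (N1) we may compute $\Clim(X)$ by pushing forward to $\bar S_F$, applying $\Psi$, and pushing forward to $\Spec k$. By \eqref{Kill} only the restriction to $S$ matters. Over $S$ the variety $X$ is the generic fiber of $\mathcal A\times_SB$, and $q$ is smooth and projective. So (N1) and the projection formula give
\[
\Clim(X)\simeq\Theta(q_*\MGL).
\]

For a projective $S$-scheme $V$, write $[V]$ for the push-forward of $\one_V$ to $S$. The map $\one\to\Psi(\one)$ on $\mathcal A_0$ is invertible away from the $r-1$ double loci. By (N3) and purity its cone on a double locus is $\one\{-1\}[1]$, after smashing with $\MGL$. With the same proviso we get distinguished triangles
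\begin{gather*}
[\mathcal A_0]\too\mathcal N\too[S\times\bar T]\{-1\}[1]^{\oplus(r-1)},\\
[\mathcal A_0]\too[A]^{\oplus r}\too[S\times\bar T]^{\oplus(r-1)} .
\end{gather*}
The last map consists of the differences of the restrictions from adjacent components. By \eqref{Kill} we may replace $c_!$ by $c_*$. So the functor $\widetilde C\wedge c_!(-\wedge q_*\MGL)$ sends $[A]$ to $C(A_B)$ and $[S\times\bar T]$ to $C(D)$. These objects lie in $\mathcal S\cap\mathcal H$ by Lemma~\ref{Split}. In particular $\Clim(X)\in\mathcal S$.

A direct summand $\cE$ of $q_*\MGL$ determines summands $H^*(A_B)_\cE$ and $H^*(D)_\cE$. The triangles give
\begin{align}
\sdim\rho\,\Theta(\cE)&=r\sdim H^*(A_B)_\cE-2(r-1)\sdim H^*(D)_\cE,\label{Euler}\\
\rho^1\Theta(\cE)&=\operatorname{coker}\Big(H^*(A_B)_\cE^{\oplus r}\xrightarrow{\ i_0^*-i_\infty^*\ }H^*(D)_\cE^{\oplus(r-1)}\Big).\label{Coker}
\end{align}

We compute the Euler characteristic of $A_B(\C)^G$ from the map $u:A_B\to A\to\PP^1$. The fibers over $0$ and $\infty$ are copies of $D$. The fiber over $-1$ is $T\times B_1\times N^{-1}(0)$, and the fibers over $\C^\times\setminus\{-1\}$ are $T\times B_1\times\bar T$. The group $G$ has $p$ fixed points on $T$ and on $\bar T$, and one on $N^{-1}(0)$. So \eqref{Lefschetz} gives
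\[
\sdim H^*(A_B)=2\sdim H^*(D)+p\chi_1-p^2\chi_1 .
\]
With \eqref{Euler} this proves the formula for $a'-b'$. The same computation with $S$ in place of $B$ gives $\sdim\rho\,\Theta(\MGL)=-rp(p-1)+O(1)$. So the odd part of $\rho\,\Theta(\MGL)$ has dimension at least $rp(p-1)+O(1)$.

For the sections $b_0$ and $b$ of \ref{AB} we have $b_0^*q^*=1$, $q_*b_*=1$ and $b_0^*b_*=0$. Hence $q^*$ and $b_*$ give a decomposition
\[
q_*\MGL\simeq\MGL\oplus\MGL\{-p\}\oplus\cE_0 .
\]
The first two summands contribute at least $2rp(p-1)+O(1)$ to $b'$. The class $\delta$ of Lemma~\ref{Delta} is the even linear form
\[
x\longmapsto\big\langle b_0^*x-b_\infty^*x,\ [\lambda]\otimes\theta\big\rangle
\]
on $H^*(D)$. It vanishes on the images of $q^*$ and $b_*$. As $\delta\neq0$, it is non-zero on $H^*(D)_{\cE_0}$. By the same lemma it vanishes on the images of $i_0^*$ and $i_\infty^*$. Placing $\delta$ on each double locus in turn, we obtain $r-1$ independent linear forms on the cokernel \eqref{Coker} for $\cE_0$. They detect classes of Tate degree $0$ in $\rho^1$, and such classes are odd. So $\cE_0$ contributes at least $r-1$ to $b'$.
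\end{proof}
\end{emptythm}

\begin{emptythm}\label{MainThm}
{\bf Theorem.}
{\it Let $L/k$ be a cyclic extension of prime degree $p$. There are a smooth projective geometrically cellular variety $V$ over $k(s)$ and an idempotent $\pi\in\End_{k(s)}(V)_\Omega$ such that:
\begin{itemize}
\item[(i)] $\pi_{L(s)}=0$ and $p\,\pi=0$;
\item[(ii)] the image of $\pi$ in $\End_{k(s)}(V)_\h$ is non-zero for every coherent theory $\h$ over $k$ with $1\notin\Tr(\h(L))$.
\end{itemize}}

\begin{proof}
Assume first that $k$ contains the $p$-th roots of unity. By Lemmas \ref{Upper} and \ref{Lower} we can fix $r$ so large that $a'>a$ and $b'>b$ for all $\Laz\to\kappa$. Let $n$ and $e$ be attached to $(a|b)$ by Lemma~\ref{Smith}, and put $V=X^n$. Through the permutations of the factors we regard $e$ as an idempotent in $\End_F(V)_\Omega\otimes\Z_{(p)}$.

Let $\Lambda=\CH(X_{L(s)})\otimes\Z_p$. The idempotent $e$ acts as zero on $\hH(\Lambda^{\otimes n})=\hH(\Lambda)^{\otimes n}$. By \ref{Lattices} it is a trace in $\End(\Lambda^{\otimes n})$. We may take homogeneous components, and Tate cohomology is unchanged by completion. So $e$ is the trace of a Chow correspondence of degree $0$ on $V_{L(s)}$ with coefficients in $\Z_{(p)}$.

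Lift this correspondence to a cobordism correspondence $\beta_1$ with $\beta_1=e\beta_1e$. Then $\Tr\beta_1=e+\nu$, where $\nu=e\nu e$ is $G$-invariant and vanishes in Chow theory. By \cite[Sect.~2]{VY07}, $\nu$ is nilpotent. Multiplying $\beta_1$ by the inverse of $e+\nu$ in the ring with unit $e$, we find $\beta=e\beta e$ with $\Tr\beta=e$. Put
\[
\pi=e-\cores_{L(s)/F}(\beta).
\]
Then $\pi_{L(s)}=e-\Tr\beta=0$. The projection formula gives $\pi\circ\cores(\beta)=0$ and $p\,\pi=0$. Hence $\pi^2=\pi e=\pi$. The $p$-primary torsion of a ring maps isomorphically onto that of its localization at $p$, so $\pi$ is an integral idempotent. This proves (i).

Given $\h$ as in (ii), choose $\kappa$ as in \ref{Adapted}. Since $\rlim$ is a tensor functor which kills corestrictions, $\pi$ acts on $\rlim(V)=\rlim(X)^{\otimes n}$ as $e$ does. This action is non-zero by Lemma~\ref{Smith}. By duality the element $\rlim(\pi)\in\rlim(V\times V)$ is non-zero. Proposition~\ref{Factor} shows that $\pi$ does not vanish in $\h$.

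For general $k$ put $k'=k(\mu_p)$ and $L'=L\otimes_kk'$. The degree $m=[k':k]$ is prime to $p$, so $L'/k'$ is cyclic with group $G$. Choose $r$, $e$ and $\beta'$ as above for $L'/k'$. Both $V$ and $e$ are defined over $k(s)$, and $\beta=m^{-1}\cores_{L'(s)/L(s)}(\beta')$ satisfies $\beta=e\beta e$ and $\Tr\beta=e$. We define $\pi$ as before and obtain (i). If $1$ were a trace in $\h(L')$, then $m$ would be a trace in $\h(L)$, and as $p$ is one, so would $1$. Thus $(*)$ passes to $L'/k'$, and the argument above shows that $\pi_{k'(s)}$ is non-zero in $\h$.
\end{proof}
\end{emptythm}

\begin{emptythm}\label{MainCor}
{\bf Corollary.}
{\it For a coherent theory $\h$ over a field $k$ the following are equivalent:
\begin{itemize}
\item[(i)] $\h(k)$ is a $\Q$-algebra;
\item[(ii)] the Rost nilpotence principle holds for all smooth projective varieties over all $F\in\Fields_k$;
\item[(iii)] it holds for all those which are geometrically cellular.
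\end{itemize}}

\begin{proof}
By Lemma~\ref{Rational} only (iii)$\Rightarrow$(i) remains. Suppose that the prime $p$ is not invertible in $\h(k)$. Let $G$ permute cyclically the variables of $L=k(t_1,\dots,t_p)$. By \ref{Coh} we have $\h(L)=h(k)$ with trivial action, so the traces are the multiples of $p$. Theorem~\ref{MainThm}, applied to $L/L^G$, gives a non-zero idempotent which vanishes over a field extension.
\end{proof}

If $\h$ is generically constant, then $\h(L)=\h(k)$ for every $L$. Since $\Q$ has cyclic extensions of all prime degrees, we obtain in particular:
\end{emptythm}

\begin{emptythm}
{\bf Corollary.}
{\it For every prime $p$ there is a smooth projective geometrically cellular variety over $\Q(s)$ which violates the Rost nilpotence principle for all generically constant coherent theories over $\Q$ in which $p$ is not invertible. These include $\Omega$, $\CH$, $\CH/p$, $K_0$, $K_0/p$, connective $K$-theory, and the Morava $K$-theories $K(n)$ at $p$ for all $n\geq1$.}
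\end{emptythm}

\begin{emptythm}
{\bf Remark.}
The varieties $V$ have very large dimension, and we have made no attempt to minimize it. Our method needs a degeneration with residue characteristic zero, so it says nothing about varieties over number fields.
\end{emptythm}

\end{document}
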